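\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{notabene}{Nota bene}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\xb}{\mathbf x}
\newcommand{\yb}{\mathbf y}
\newcommand{\ub}{\bar u}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\DC}{DC}
\DeclareMathOperator{\Var}{Var}

\title{On Kakutani rigidity of horocycle flows on moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
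We study time-changes of horocycle flows on moduli spaces of translation surfaces. Let $\mu$ be an ergodic $\SL_2(\R)$-invariant probability measure on a stratum, not carried by a single orbit. Suppose that its horocycle flow is a factor of an integrable time-change of the horocycle flow of some $\SL_2(\R)$-action with a spectral gap. We prove that the time-change is cohomologous to a constant, and that $\mu$ is a factor of the whole action. This classifies the horocycle flows of all ergodic $\SL_2(\R)$-invariant measures on strata up to Kakutani equivalence. In particular, Thurston's earthquake flow is not loosely Kronecker, and its Kakutani class determines the genus.
\end{abstract}

\section{Introduction}

\subsection{Horocycle flows on moduli spaces.}
The group $G=\SL_2(\R)$ acts on every stratum $X$ of unit area translation surfaces. We write
\[
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
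a_s=\begin{pmatrix}e^s&0\\0&e^{-s}\end{pmatrix},\qquad
\ub_c=\begin{pmatrix}1&0\\c&1\end{pmatrix},
\]
and for any action of $G$ we call $(u_t)$ the \emph{horocycle flow}. Eskin and Mirzakhani~\cite{EM} proved that every ergodic $G$-invariant probability measure $\mu$ on $X$ is \emph{affine}. Such a measure has a \emph{dimension} $\dim\mu\ge2$, the complex dimension of the cone over its support, and $\dim\mu=2$ exactly when $\mu$ is carried by one orbit. The main examples are the Masur--Veech measures.

The horocycle flow on $X$ is usually compared with unipotent flows on homogeneous spaces, but the comparison has limits: Chaika, Smillie and Weiss~\cite{CSW} found orbit closures of fractional dimension and orbits that equidistribute for no measure. See~\cite{CW} for a survey. A further reason to study this flow is Mirzakhani's theorem~\cite{Mi} that, on the principal stratum of quadratic differentials, it is measurably isomorphic to Thurston's earthquake flow. Arana-Herrera and Wright~\cite{AW} determined the continuous symmetries of the latter.

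\subsection{Kakutani equivalence.}
Let $(u_t)$ be an ergodic flow on a probability space $(Y,\nu)$ and let $\alpha\in L^1(\nu)$ be positive. The \emph{time-change generated by $\alpha$} is the flow which takes time $\int_0^t\alpha(u_ry)\,dr$ to travel from $y$ to $u_ty$. It preserves the normalisation of $\alpha\nu$. Two flows are \emph{Kakutani equivalent} if one is isomorphic to a time-change of the other, and a flow is \emph{loosely Kronecker} if it is Kakutani equivalent to an irrational linear flow on the two-torus~\cite{Ka,ORW}. This relation is much coarser than isomorphism. For instance, all horocycle flows on finite volume quotients of $G$ are loosely Kronecker~\cite{Ra78,KVW}, whereas their Cartesian squares are not~\cite{Ra79,KVW}.

\subsection{Rigidity of time-changes of unipotent flows.}
Ratner~\cite{Ra86} proved that isomorphisms between sufficiently regular time-changes of classical horocycle flows are algebraic, up to a displacement along orbits. Her method was extended by Tang~\cite{Ta} and by Artigiani, Flaminio and Ravotti~\cite{AFR}, still for regular time-changes. Kanigowski, Vinhage and Wei~\cite{KVW} determined which unipotent flows on semisimple quotients are loosely Kronecker. Answering a question of Ratner~\cite{Ra94}, Lindenstrauss and Wei~\cite{LW} then showed that, for groups without compact factors, the remaining ones are rigid under all integrable time-changes. Recently Nguyen and Wei~\cite{NW} extended this to unipotent flows contained in an $\mathfrak{sl}_2$-triple of any real linear algebraic group.

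In all these works both spaces are homogeneous, and the proofs rely on the polynomial divergence of nearby orbits. On a stratum, divergence is governed by the Kontsevich--Zorich cocycle and is not given by polynomials. Apart from the loci which are themselves homogeneous, such as tori with marked points, we know of no earlier result on the Kakutani class of the horocycle flow of an affine measure. In particular, to our knowledge it was open whether the earthquake flow is loosely Kronecker.

\subsection{Statement of results.}
We solve the Kakutani equivalence problem for all affine measures. In the main theorem only the target is a moduli space. The source is any probability preserving action of $G$ with a spectral gap (see \S\ref{sec:gap}), and the time-change is only assumed integrable. Composing with a suitable $a_s$, we may always normalise its mean to be one.

\begin{bigtheorem}\label{thm:A}
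Let $\mu$ be an affine measure on a stratum $X$, with $\dim\mu\ge3$, and let $(Y,\nu)$ be a $G$-space with a spectral gap. Let $\alpha>0$ satisfy $\int\alpha\,d\nu=1$. Let $\psi\colon Y\to X$ be a factor map from the time-change generated by $\alpha$ of the horocycle flow of $Y$ to the horocycle flow of $(X,\mu)$. Then the following hold.
\begin{enumerate}
\item As $s\to+\infty$, the maps $\psi_s(y)=a_{-s}\psi(a_sy)$ converge in measure to a $G$-equivariant map $\zeta\colon Y\to X$ with $\zeta_*\nu=\mu$.
\item The function $\alpha$ is cohomologous to $1$: there is a measurable $\sigma\colon Y\to\R$ such that, for a.e.\ $y$ and all $t$,
\[
\int_0^t\alpha(u_ry)\,dr=t+\sigma(y)-\sigma(u_ty).
\]
The map $\Psi(y)=u_{\sigma(y)}\psi(y)$ is a factor map between the unperturbed horocycle flows, and it is an isomorphism if $\psi$ is.
\end{enumerate}
\end{bigtheorem}

Affine measures have a spectral gap, so we can take a second moduli space as the source.

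\begin{bigtheorem}\label{thm:B}
Let $\mu_1,\mu_2$ be affine measures on strata $X_1,X_2$. Their horocycle flows are Kakutani equivalent if and only if $\dim\mu_1=\dim\mu_2=2$ or the $G$-spaces $(X_1,\mu_1)$ and $(X_2,\mu_2)$ are isomorphic. The horocycle flow of an affine measure is loosely Kronecker if and only if the measure is carried by a single orbit of $G$.
\end{bigtheorem}

The graph of an isomorphism of the two $G$-spaces carries an ergodic invariant measure on $X_1\times X_2$. Such measures are shown to be affine in the preprint~\cite{BEFR}, but we do not use this.

\begin{bigtheorem}\label{thm:C}
In genus at least two, the earthquake flow is not loosely Kronecker, and earthquake flows of different genera are not Kakutani equivalent. A time-change of the earthquake flow, with generator of mean one, is isomorphic to the earthquake flow only if the generator is cohomologous to $1$.

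The same holds for the horocycle flows of the Masur--Veech measures on connected components of strata of genus at least two, with the dimension in place of the genus.
\end{bigtheorem}

\begin{notabene}
Our starting point is the proof of Ratner's Basic Lemma given in~\cite[\S4]{AFR}. There, the times at which two orbits are close are sorted according to the lift realising the proximity. Pushing by the diagonal flow into a fixed compact set shows that different lifts occur far apart, and a lemma of Solovay from~\cite{Ra79} then singles out one lift. The maps $\psi_s$ and the treatment of $\ub_c$ go back to~\cite{Ra82,Ra86}, and limits of graph joinings are used in~\cite{AFR}. For time-changes without regularity, the need to exclude almost periodic points appears in~\cite{Ra79,KVW,LW}; in~\cite{LW} this is done with Remez-type inequalities, as it is here.

Two steps differ from these works. First, we replace polynomial divergence by an estimate that needs the orbits to be close at two instants only (Lemma~\ref{lem:two}). It rests on Forni's bound for the second Lyapunov exponent. Second, Lindenstrauss and Wei obtain the convergence of $\psi_s$ from a pointwise ergodic theorem for actions with a spectral gap. We use the gap instead to show that limit joinings are ergodic, and conclude by a continuity argument in the spirit of Popa's spectral gap rigidity~\cite{Po}. This step uses no geometry of the source.
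\end{notabene}

\subsection*{Outline of the paper.}
In \S\ref{sec:prelim} we fix the setting and introduce two conditions satisfied by almost every surface. In \S\ref{sec:geometry} we study pairs of nearby horocycles, and in \S\ref{sec:basic} we prove the Basic Lemma. We use it in \S\ref{sec:equiv} to show that the maps $\psi_s$ are asymptotically $G$-equivariant. Theorem~\ref{thm:A} is proved in \S\ref{sec:main}, and Theorems~\ref{thm:B} and~\ref{thm:C} in \S\ref{sec:BC}. The appendix contains a Diophantine estimate, which is the only step in the proof of Theorem~\ref{thm:A} that needs $\dim\mu\ge3$.

\section{Preliminaries}\label{sec:prelim}

We denote by $\|g\|$ the operator norm of a matrix and by $|A|$ the Lebesgue measure of $A\subset\R$. Note that $a_su_ta_{-s}=u_{e^{2s}t}$ and $a_s\ub_ca_{-s}=\ub_{e^{-2s}c}$.

\subsection{Time-changes and spectral gap.}\label{sec:gap}
A \emph{$G$-space} is a standard probability space $(Y,\nu)$ with a measure preserving Borel action of $G$. It has a \emph{spectral gap} if the functions of mean zero in $L^2(\nu)$ contain no almost invariant vectors. In this case the action is ergodic, and by~\cite[Proposition~G.4.2]{BHV} there are a compactly supported probability measure $m$ on $G$ and a constant $C_Y$ such that
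\begin{equation}\label{eq:gap}
\Var_\nu(F)\le C_Y\int_G\|F\circ g-F\|^2_{L^2(\nu)}\,dm(g)\qquad\text{for all }F\in L^2(\nu).
\end{equation}

We use three standard facts from~\cite{Zi}. On an ergodic $G$-space, the flows $(u_t)$ and $(a_s)$ are mixing. Every $G$-space has a model which is a continuous action on a compact metric space. A map which is equivariant almost everywhere, for each element of $G$ or of a flow, agrees almost everywhere with one which is exactly equivariant on an invariant conull set.

Until the end of \S\ref{sec:main} we keep the hypotheses of Theorem~\ref{thm:A}, and we use a compact model for $Y$. Set $z(y,t)=\int_0^t\alpha(u_ry)\,dr$. This is a cocycle, that is, $z(y,t+t')=z(y,t)+z(u_ty,t')$. On a $(u_t)$-invariant conull set $Y_0$ it is finite, $z(y,t)/t\to1$ as $|t|\to\infty$, and $\psi(u_ty)=u_{z(y,t)}\psi(y)$ for all $t$. Hence, for $y\in a_{-s}Y_0$,
\begin{equation}\label{eq:zs}
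\psi_s(u_ty)=u_{z_s(y,t)}\psi_s(y),\qquad z_s(y,t)=e^{-2s}z(a_sy,e^{2s}t).
\end{equation}
Since $\psi_*(\alpha\nu)=\mu$, we have $\psi_*\nu=f\mu$ for some $f\in L^1(\mu)$. By mixing,
\begin{equation}\label{eq:marg}
(\psi_s)_*\nu=(f\circ a_s)\,\mu\longrightarrow\mu\quad\text{weakly as }s\to\infty.
\end{equation}

\subsection{Strata and their metric.}
Let $S$ be a closed oriented surface and $\Sigma\subset S$ a non-empty finite set. Let $\cT$ be the space of marked translation structures on $S$, of any area, with prescribed cone angles at $\Sigma$; the angle $2\pi$ is allowed. The mapping class group $\Gamma$ acts properly discontinuously on $\cT$ and commutes with $\GL_2^+(\R)$. The stratum $X$ is the unit area locus of $\cT/\Gamma$. Points of $\cT$ are written in boldface.

Put $H=H^1(S,\Sigma;\R)$. The period map $\Per\colon\cT\to H^2=H\times H$ is a local homeomorphism. It is equivariant for the action
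\[
g(w_1,w_2)=(g_{11}w_1+g_{12}w_2,\ g_{21}w_1+g_{22}w_2),
\]
and each $\gamma\in\Gamma$ acts on $H$ by an integer matrix $B_\gamma$. If $\Per\xb=(Z_1,Z_2)$, the area of $\xb$ is $\langle Z_1,Z_2\rangle$, where $\langle\cdot,\cdot\rangle$ is the pull-back to $H$ of the intersection form. We write $\xb+w$ for the endpoint of the path from $\xb$ with periods $\Per\xb+\theta w$, $0\le\theta\le1$, whenever this path exists. Then $g(\xb+w)=g\xb+gw$.

We use the theorem of Eskin and Mirzakhani~\cite[Theorem~1.4]{EM} in the following form. Up to a null set, the cone over $\mu$ is covered by countably many period charts. In each of them it is equivalent to Lebesgue measure on an open subset of $W\times W$, where $W\subset H$ is a subspace of dimension $\dim\mu$. By Avila and Gou\"ezel~\cite{AG}, the $G$-space $(X,\mu)$ has a spectral gap.

The Avila--Gou\"ezel--Yoccoz norm of $w\in H^2$ at $\xb$ is
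\[
\|w\|_\xb=\sup_{\beta}\frac{|w(\beta)|}{|\Per(\xb)(\beta)|},
\]
where $\beta$ runs over the saddle connections of $\xb$. For $v\in H$ we put $\|v\|_\xb=\|(v,0)\|_\xb$. This norm is continuous and $\Gamma$-invariant, and it defines a complete Finsler distance $d$ on $\cT$~\cite[\S2.2.2]{AGY}. We also write $d$ for the induced distance on $X$. By~\cite[Proposition~5.5]{AG},
\begin{equation}\label{eq:AG}
\|w\|_\yb\le e^{d(\xb,\yb)}\|w\|_\xb .
\end{equation}
The definition of the norm gives, for $g\in\GL_2^+(\R)$,
\begin{equation}\label{eq:lip}
\begin{gathered}
\|gw\|_\xb\le\|g\|\,\|w\|_\xb,\qquad \|w\|_{g\xb}\le\|g^{-1}\|\,\|w\|_\xb,\\
d(g\xb,g\yb)\le\|g\|\,\|g^{-1}\|\,d(\xb,\yb).
\end{gathered}
\end{equation}
In particular, positive scalars act by isometries. Integrating~\eqref{eq:AG} along paths, we get
\begin{equation}\label{eq:small}
\begin{aligned}
d(\xb,\xb+w)&\le2\|w\|_\xb&&\text{if }\|w\|_\xb\le\tfrac12,\\
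d(\xb,g\xb)&\le2\|g-I\|&&\text{if }\|g-I\|\le\tfrac12,\\
\|\Per\yb-\Per\xb\|_\xb&\le2d(\xb,\yb)&&\text{if }d(\xb,\yb)\le\tfrac12.
\end{aligned}
\end{equation}
Indeed, the length $\ell(\theta)$ of the segment from $\xb$ to $\xb+\theta w$ satisfies $\ell'\le e^{\ell}\|w\|_\xb$, which gives the first line. The second is the case $w=(g-I)\Per\xb$. In the third, the left side is at most $e^{d(\xb,\yb)}-1$.

\subsection{Two generic conditions.}
For $\Per\xb=(Z_1,Z_2)$, let
\[
V_\xb=\{v\in H:\langle v,Z_1\rangle=\langle v,Z_2\rangle=0\}.
\]
Then $H=\R Z_1\oplus\R Z_2\oplus V_\xb$, and $V_{g\xb}=V_\xb$ for all $g\in G$.

\begin{lemma}\label{lem:forni}
There is $\kappa\in(0,\frac12)$ such that, for $\mu$-a.e.\ $x$, there is a constant $C$ for which the lifts $\xb$ of $x$ satisfy
\begin{equation}\label{eq:contr}
\|v\|_{a_{-s}\xb}\le Ce^{(1-2\kappa)s}\|v\|_\xb\qquad\text{for all }v\in V_\xb,\ s\ge0.
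\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:lip}, Oseledets' theorem applies to the bundle $V$ over the flow $(a_s)$. This bundle is an extension of the symplectic complement of the tautological plane in $H^1(S;\R)$ by the kernel of $H\to H^1(S;\R)$. The monodromy on the kernel is finite, so the exponents there vanish. Forni proved that the second Kontsevich--Zorich exponent of any ergodic invariant probability measure is smaller than $1$~\cite[Corollary~2.2]{Fo}. So the exponents on the complement lie in $(-1,1)$. He uses the Hodge norm, but by recurrence the two continuous norms give the same exponents. Choose $1-2\kappa$ larger than the absolute values of all the exponents of $V$.
\end{proof}

The second condition says that the $G$-orbit of a point does not return too close to it, too early. Let $N=3(\dim H)^2+4$.

\begin{definition}[The Diophantine Condition]\label{def:DC}
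A point $x\in X$ satisfies $\DC(C)$ if the following hold for one, and hence for every, lift $\xb$ of $x$.
\begin{enumerate}
\item If $\gamma\in\Gamma$ and $\gamma\xb\ne\xb$, then $d(\gamma\xb,c\,\xb)\ge1/C$ for all $c>0$.
\item If $\gamma\in\Gamma$, $g\in\GL_2^+(\R)$, $\|g^{\pm1}\|\le P$ and $\delta=d(\gamma g^{-1}\xb,\xb)<\frac12$, then $\|g-cI\|\le CP^N\delta$ for some $c\in\R$.
\end{enumerate}
\end{definition}

The points satisfying $\DC(C)$ form a closed set. The next statement is proved in the appendix.

\begin{proposition}\label{prop:DC}
If $\dim\mu\ge3$, then $\mu$-a.e.\ point satisfies $\DC(C)$ for some $C$.
\end{proposition}

\section{The geometry of the horocycle flow}\label{sec:geometry}

\subsection{Transverse coordinates.}\label{sec:coord}
Let $\xb\in\cT$. The map $(h,v)\mapsto h(\Per\xb+v)$ is injective on $\GL_2^+(\R)\times V_\xb^2$. It is a local diffeomorphism at $(I,0)$ and depends continuously on $\xb$. Therefore, for every compact $K\subset X$ and every $\eta>0$, there is $\varepsilon>0$ with the following property. If $\xb$ lifts a point of $K$ and $d(\xb,\yb)<\varepsilon$, then
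\begin{equation}\label{eq:coord}
\yb=h(\xb+v),\qquad v\in V_\xb^2,\qquad\|h-I\|\le\eta,\qquad\|v\|_\xb\le\eta.
\end{equation}
We call $(h,v)$ the \emph{coordinates} of $\yb$ relative to $\xb$. They are determined by the periods of the two points. The coordinates of $u_{\ell'}\yb$ relative to $u_\ell\xb$ are thus $(u_{\ell'}hu_{-\ell},\,u_\ell v)$, where $u_\ell v=(v_1+\ell v_2,v_2)$ and
\begin{equation}\label{eq:entries}
u_{\ell'}hu_{-\ell}=\begin{pmatrix}h_{11}+\ell'h_{21}&h_{12}-\ell h_{11}+\ell'(h_{22}-\ell h_{21})\\ h_{21}&h_{22}-\ell h_{21}\end{pmatrix}.
\end{equation}
Likewise, the coordinates of $a_{-s}\yb$ relative to $a_{-s}\xb$ are
\begin{equation}\label{eq:renorm}
a_{-s}ha_s=\begin{pmatrix}h_{11}&e^{-2s}h_{12}\\e^{2s}h_{21}&h_{22}\end{pmatrix},\qquad a_{-s}v=(e^{-s}v_1,e^sv_2).
\end{equation}

\subsection{Orbits which are close at two times.}
The next lemma makes no assumption on the two orbits between the two instants.

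\begin{lemma}\label{lem:two}
Let $|\ell|\ge1$, and assume that $\xb$ and $u_\ell\xb$ satisfy~\eqref{eq:contr} with the constant $C$. Let $\eta\le\min\{1/100,1/(4C)\}$. Suppose that $h\in\GL_2^+(\R)$, $v\in V_\xb^2$ and $\ell'\in\R$ are such that
\[
\|h-I\|,\quad\|v\|_\xb,\quad\|u_{\ell'}hu_{-\ell}-I\|,\quad\|u_\ell v\|_{u_\ell\xb}
\]
are all at most $\eta$. Then, whenever $1\le e^{2s}\le|\ell|$,
\begin{equation}\label{eq:two}
\|a_{-s}ha_s-I\|\le\tfrac1{10},\qquad\|a_{-s}v\|_{a_{-s}\xb}\le e^{-2\kappa s}.
\end{equation}
\end{lemma}

\begin{proof}
The lower right entry of~\eqref{eq:entries} gives $|\ell h_{21}|\le2\eta$. By~\eqref{eq:renorm}, this proves the first bound.

Define $s_1\ge s$ by $e^{2s_1}=|\ell|$. We apply~\eqref{eq:contr} to $v_1$ at $\xb$, and to $v_1+\ell v_2$ at $u_\ell\xb$. Since $a_{-s_1}u_\ell\xb=u_{\pm1}a_{-s_1}\xb$ and $\|u_{\pm1}\|\le2$, we obtain
\[
\|v_1\|_{a_{-s_1}\xb}\le C\eta e^{(1-2\kappa)s_1},\qquad\|v_1+\ell v_2\|_{a_{-s_1}\xb}\le2C\eta e^{(1-2\kappa)s_1}.
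\]
Subtracting gives $e^{s_1}\|v_2\|_{a_{-s_1}\xb}\le3C\eta e^{-2\kappa s_1}$. By~\eqref{eq:lip},
\[
e^s\|v_2\|_{a_{-s}\xb}\le e^{s_1}\|v_2\|_{a_{-s_1}\xb}\le3C\eta e^{-2\kappa s}.
\]
Finally, $e^{-s}\|v_1\|_{a_{-s}\xb}\le C\eta e^{-2\kappa s}$ by~\eqref{eq:contr}. Adding the last two estimates proves the second bound.
\end{proof}

\subsection{A closing lemma.}
Suppose that two orbits are close at two times, through lifts which differ by $\gamma\in\Gamma$. We show that $\gamma$ is inessential if the transverse coordinates are small enough. Let $N_1=2N+6$.

\begin{lemma}\label{lem:closing}
For every $C\ge1$ there is $\delta_0(C)>0$ with the following property. Let $\xb$ lift a point satisfying $\DC(C)$. Let $P\ge1$, $0\le r,r'\le P$ and $\gamma\in\Gamma$, and assume that
\begin{equation}\label{eq:closing}
k_2(u_r\xb+w_2)=\gamma u_{r'}k_1(\xb+w_1),
\end{equation}
where $\|k_i-I\|\le1/10$ for $i=1,2$, and both $\|w_1\|_\xb$ and $\|w_2\|_{u_r\xb}$ are at most $\delta_0(C)P^{-N_1}$. Then $\gamma\xb=\xb$.
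\end{lemma}

\begin{proof}
Write $\delta=\delta_0P^{-N_1}$. All smallness requirements on $\delta_0$ below depend only on $C$ and $N$. Put $g=(u_{r'}k_1)^{-1}k_2u_r$, so that $\|g^{\pm1}\|\le5P^2$. Equation~\eqref{eq:closing} reads
\[
\xb+u_{-r}w_2=\gamma g^{-1}(\xb+w_1),
\]
and $\|u_{-r}w_2\|_\xb\le4P^2\delta$. By~\eqref{eq:lip} and~\eqref{eq:small},
\begin{equation}\label{eq:return}
d(\gamma g^{-1}\xb,\xb)\le50P^4\delta+8P^2\delta\le58P^4\delta.
\end{equation}
The second part of $\DC(C)$ provides $c\in\R$ with
\[
\|g-cI\|\le C'\delta_0P^{-2},\qquad C'=58\cdot5^NC.
\]

We claim that $c>0$. For small $\delta_0$, all entries of
\[
k_2u_r-cu_{r'}k_1=u_{r'}k_1(g-cI)
\]
have absolute value at most $1/100$. Suppose that $c\le0$. The upper right entry is
\[
(k_2)_{11}r+(k_2)_{12}+|c|\big((k_1)_{12}+r'(k_1)_{22}\big).
\]
As $r,r'\ge0$, it follows that $0.9|c|r'\le0.11+0.1|c|$, and so $|c|r'\le1+|c|$. The upper left entry then satisfies
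\[
(k_2)_{11}+|c|\big((k_1)_{11}+r'(k_1)_{21}\big)\ge0.9+0.9|c|-0.1(1+|c|)\ge0.8,
\]
a contradiction.

Hence $c\ge\|g^{-1}\|^{-1}-\|g-cI\|\ge1/(10P^2)$ for small $\delta_0$, and $\|c^{-1}g-I\|\le10C'\delta_0$. Using~\eqref{eq:lip}, \eqref{eq:small} and~\eqref{eq:return},
\[
d(\gamma\xb,c\,\xb)\le d(\gamma\xb,g\xb)+d(c^{-1}g\xb,\xb)\le25\cdot58\,P^8\delta+20C'\delta_0 .
\]
Since $N_1\ge8$, this is less than $1/C$ for small $\delta_0$. The first part of $\DC(C)$ gives $\gamma\xb=\xb$.
\end{proof}

\section{The Basic Lemma}\label{sec:basic}

\subsection{Good sets.}
We fix $b=\kappa/(8N_1)$. By Proposition~\ref{prop:DC}, we can also fix $C_0\ge1$ and a compact set $K_0\subset X$ of positive measure whose points satisfy $\DC(C_0)$.

\begin{definition}\label{def:good}
A compact set $K\subset X$ is \emph{good} if there are $C_1\ge1$ and $s_0>0$ such that every $x\in K$ has the following properties.
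\begin{enumerate}
\item It satisfies $\DC(C_1)$, and its lifts satisfy~\eqref{eq:contr} with the constant $C_1$.
\item For every $s\ge s_0$ there is $s'\in[(1-b)s,s]$ with $a_{-s'}x\in K_0$.
\end{enumerate}
\end{definition}

The second property is a form of the Frequently Bounded Radius Condition of~\cite{AFR}. By Birkhoff's theorem, almost every $x$ has it for some $s_0$. Together with Lemma~\ref{lem:forni} and Proposition~\ref{prop:DC}, this shows that there are good sets of measure arbitrarily close to $1$.

\subsection{Statement of the Basic Lemma.}

\begin{definition}\label{def:match}
Let $K\subset X$, $T\ge M\ge2$ and $\varepsilon>0$. A \emph{$(K,M,\varepsilon)$-matching of length $T$} between $x,x'\in X$ consists of a non-decreasing function $\tau\colon[0,T]\to\R$ with $\tau(0)=0$ and a measurable set $A\subset[0,T]$ such that:
\begin{enumerate}
\item $0\in A$, and $|A\cap[0,t]|\ge0.9\,t$ for all $t\in[M,T]$;
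\item if $t\in A$, then $u_tx\in K$ and $d(u_tx,u_{\tau(t)}x')<\varepsilon$;
\item if $t<t'$ belong to $A$, then $\tau(t')-\tau(t)\le2(t'-t)+M$.
\end{enumerate}
\end{definition}

\begin{lemma}[Basic Lemma]\label{lem:basic}
For every good set $K$ and every $M\ge2$ there is $\varepsilon=\varepsilon(K,M)\in(0,1)$ such that the following holds. Let $(\tau,A)$ be a $(K,M,\varepsilon)$-matching of length $T$ between $x$ and $x'$, and let $\xb,\xb'$ be lifts with $d(\xb,\xb')<\varepsilon$. Then $\xb'=h(\xb+v)$ with $v\in V_\xb^2$ and $\|h-I\|\le1/100$, and
\begin{enumerate}
\item the set $A_0=\{t\in[0,T]:\|u_{\tau(t)}hu_{-t}-I\|\le1/100\}$ has measure at least $0.8\,T$;
\item the estimates~\eqref{eq:two} hold whenever $1\le e^{2s}\le T/2$.
\end{enumerate}
\end{lemma}

\subsection{Comments on the proof.}
We sort the times in $A$ into classes, according to the lift of $x'$ whose orbit is close to that of $\xb$. We have no control on the shape of a class, so we do not try to build intervals out of it, as is done in the homogeneous case. Only its diameter matters. Lemmas~\ref{lem:two} and~\ref{lem:closing} show that two classes of diameter larger than $2L$ are at distance at least $L^{1+b}$. The following variant of Solovay's lemma then shows that one class has large density.

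Given an equivalence relation on a set of real numbers, we say that $t$ is \emph{$L$-long} if it is equivalent to some $t'$ with $|t'-t|\ge L$.

\begin{lemma}\label{lem:solovay}
Given $L_0\ge1$ and $M\ge2$, there is $R\ge M$ with the following property. Let $T\ge M$, and let $A\subset[0,T]$ satisfy condition~1 of Definition~\ref{def:match}. Suppose that $A$ is partitioned into measurable equivalence classes, so that:
\begin{enumerate}
\item[(a)] two points at distance at most $R$ are equivalent;
\item[(b)] for every $L\ge L_0$, two $L$-long points at distance at most $L^{1+b}$ are equivalent.
\end{enumerate}
Then the class of $0$ has measure at least $0.8\,T$.
\end{lemma}

\begin{proof}
Put $L_j=2^jL_0$. Increasing $L_0$, we may assume that $\sum_{j\ge0}L_j^{-b}\le10^{-3}$. Choose $R\ge\max\{M,1000L_0\}$ with $(R/1000)^{1+b}\ge R$. If $T\le R$, there is only one class and we are done.

Let $R\le t\le T$, and let $J$ be the largest index with $L_J\le t/1000$. We sort the classes meeting $[0,t]$ by their diameter.

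By (a), there are at most $t/R+1\le2t/R$ classes meeting $[0,t]$. Those of diameter at most $2L_0$ thus cover a set of measure at most $0.004\,t$.

If the diameter of a class lies in $(2L_j,4L_j]$, all its points are $L_j$-long. By (b), at most $tL_j^{-1-b}+1$ such classes meet $[0,t]$. For $0\le j\le J$, they cover in total a set of measure at most
\[
\sum_{j=0}^J\big(4tL_j^{-b}+4L_j\big)\le0.012\,t.
\]

The points of the remaining classes are $L_{J+1}$-long, and $L_{J+1}^{1+b}\ge(t/1000)^{1+b}\ge t$. By (b), there is only one such class $\mathcal C_t$, and $|\mathcal C_t\cap[0,t]|\ge0.88\,t$.

If $t\le t'\le\min\{2t,T\}$, then $|[0,t]\setminus\mathcal C_{t'}|\le0.24\,t$. So $\mathcal C_{t'}$ meets $\mathcal C_t$, and the two coincide. Therefore $\mathcal C_T=\mathcal C_R$, which is the class of $0$ by (a).
\end{proof}

\subsection{Proof of the Basic Lemma.}
\emph{Choice of constants.} Let $C_1,s_0$ be as in Definition~\ref{def:good}. Since $(1-b)\kappa\ge\kappa/2$ and $2bN_1=\kappa/4$, there is $L_0\ge e^{2s_0}$ such that, for all $L\ge L_0$,
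\begin{equation}\label{eq:L0}
M\le L^{2b},\qquad L^{-(1-b)\kappa}\le\delta_0(C_0)\,(3L^{2b})^{-N_1}.
\end{equation}
Let $R$ be given by Lemma~\ref{lem:solovay}, and put
\[
\eta=\min\Big\{\frac1{100},\ \frac1{4C_1},\ \delta_0(C_1)(2R+M)^{-N_1}\Big\}.
\]
Choose $\varepsilon<1/(2C_1)$ so that~\eqref{eq:coord} holds for $K$ and $\eta$.

\emph{The classes.} For $t\in A$, let $\cL(t)$ be the set of lifts $\yb$ of $x'$ with $d(u_t\xb,u_{\tau(t)}\yb)<\varepsilon$. It is non-empty and invariant under the stabiliser $\Gamma_\xb$ of $\xb$, which is also the stabiliser of every point of $G\xb$. If $\yb$ and $\gamma\yb$ both belong to $\cL(t)$, then $d(\gamma u_t\xb,u_t\xb)<2\varepsilon$, and $\DC(C_1)$ gives $\gamma\in\Gamma_\xb$. So $\cL(t)$ is a single orbit of $\Gamma_\xb$.

We declare $t$ and $t'$ equivalent if $\cL(t)=\cL(t')$. There are countably many classes, and they are measurable.

Let $t_1<t_2$ belong to $A$. Pick $\yb_i\in\cL(t_i)$, write $\yb_2=\gamma\yb_1$, and let $(h^{(i)},v^{(i)})$ be the coordinates of $u_{\tau(t_i)}\yb_i$ relative to $u_{t_i}\xb$. They are $\eta$-small in the sense of~\eqref{eq:coord}. For $s\ge0$, set
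\begin{gather*}
\xb_*=a_{-s}u_{t_1}\xb,\qquad r=e^{-2s}(t_2-t_1),\qquad r'=e^{-2s}(\tau(t_2)-\tau(t_1)),\\
k_i=a_{-s}h^{(i)}a_s,\qquad w_i=a_{-s}v^{(i)}.
\end{gather*}
Applying $a_{-s}$ to the identity $u_{\tau(t_2)}\yb_2=\gamma u_{\tau(t_2)-\tau(t_1)}u_{\tau(t_1)}\yb_1$, we obtain~\eqref{eq:closing} with $\xb_*$ in place of $\xb$. Moreover $0\le r'\le2r+M$. Whenever Lemma~\ref{lem:closing} applies, it gives $\gamma\in\Gamma_\xb$, so that $t_1$ and $t_2$ are equivalent.

\emph{Condition (a).} If $t_2-t_1\le R$, take $s=0$. By the choice of $\eta$, Lemma~\ref{lem:closing} applies with $C=C_1$ and $P=2R+M$.

\emph{Condition (b).} Suppose that $t_1,t_2$ are $L$-long, with $L\ge L_0$, and that $t_2-t_1\le L^{1+b}$. As $u_{t_1}x\in K$, we can choose $s$ with $L^{1-b}\le e^{2s}\le L$ such that $\xb_*$ lifts a point of $K_0$. Then $r,r'\le3L^{2b}$.

For each $i$ there is $t_i'\in A$ with $|t_i'-t_i|\ge L$ and $\yb_i\in\cL(t_i')$. The coordinates of $u_{\tau(t_i')}\yb_i$ relative to $u_{t_i'}\xb$ are $\eta$-small as well. By \S\ref{sec:coord}, Lemma~\ref{lem:two} therefore applies at $u_{t_i}\xb$, with $\ell=t_i'-t_i$ and $\ell'=\tau(t_i')-\tau(t_i)$. It gives $\|k_i-I\|\le1/10$ and
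\[
\max\{\|w_1\|_{\xb_*},\|w_2\|_{u_r\xb_*}\}\le e^{-2\kappa s}\le L^{-(1-b)\kappa}.
\]
By~\eqref{eq:L0}, Lemma~\ref{lem:closing} applies with $C=C_0$ and $P=3L^{2b}$.

\emph{Conclusion.} By Lemma~\ref{lem:solovay}, the class of $0$ has measure at least $0.8\,T$. We have $\xb'\in\cL(0)$, so for $t$ in this class the coordinates $(u_{\tau(t)}hu_{-t},u_tv)$ are $\eta$-small. This proves the first assertion. The class contains some $\ell\ge T/2\ge1$, and Lemma~\ref{lem:two} gives the second.\qed

\subsection{The renormalised form.}
For $c\in\R$ and $c\theta\ne1$, let $q_c(\theta)=\theta/(1-c\theta)$. By~\eqref{eq:entries},
\begin{equation}\label{eq:q}
u_{q_c(\theta)}\,\ub_c\,u_{-\theta}=\begin{pmatrix}(1-c\theta)^{-1}&0\\c&1-c\theta\end{pmatrix}.
\end{equation}
Thus $q_c$ is the reparametrisation which keeps the orbits of $x$ and $\ub_cx$ close. We now prove an asymptotic converse.

\begin{corollary}\label{cor:renorm}
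Let $K$ be good, $M\ge2$, $\varepsilon=\varepsilon(K,M)$ and $|c|\le1/10$. Let $s_n\to\infty$, and let $(\tau_n,A_n)$ be $(K,M,\varepsilon)$-matchings of length $2e^{2s_n}$ between $x_n$ and $x_n'$. If $e^{-2s_n}\tau_n(e^{2s_n}\theta)\to q_c(\theta)$ uniformly for $\theta\in[0,2]$, then
\[
d(a_{-s_n}x_n',\ \ub_ca_{-s_n}x_n)\to0.
\]
\end{corollary}

\begin{proof}
We omit the index $n$. Let $(h,v)$ and $A_0$ be given by the Basic Lemma, and put $k=a_{-s}ha_s$ and $w=a_{-s}v$. Then
\[
a_{-s}\xb'=k(a_{-s}\xb+w),\qquad\|k-I\|\le\tfrac1{10},\qquad\|w\|_{a_{-s}\xb}\to0,\qquad k_{12}\to0.
\]
For $t=e^{2s}\theta\in A_0$, divide the upper right entry of $u_{\tau(t)}hu_{-t}$ by $e^{2s}$. We find that
\[
-\theta k_{11}+q_c(\theta)(k_{22}-\theta k_{21})\to0
\]
uniformly on $e^{-2s}A_0$. Multiplying by $(1-c\theta)/\theta$, we get
\[
(k_{22}-k_{11})+\theta(ck_{11}-k_{21})\to0
\]
uniformly on $e^{-2s}A_0\cap[\frac14,2]$. This set has measure at least $1.35$, so it contains two points at distance at least $1$. Both coefficients therefore tend to zero, that is, $k-k_{11}\ub_c\to0$.

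As $\xb$ and $\xb'$ have area one, $\det k\cdot(1+\langle v_1,v_2\rangle)=1$. The number $\langle v_1,v_2\rangle$ is unchanged when $v$ is replaced by $a_{-s'}v$. Choose $s'\in[(1-b)s,s]$ with $a_{-s'}x\in K_0$. By compactness of $K_0$ and~\eqref{eq:two}, we have $\langle v_1,v_2\rangle=O(e^{-4\kappa s'})$. Hence $\det k\to1$, and so $k\to\ub_c$. The conclusion follows from~\eqref{eq:lip} and~\eqref{eq:small}.
\end{proof}

\section{Asymptotic equivariance}\label{sec:equiv}

This section is devoted to the following statement, which does not use the spectral gap.

\begin{proposition}\label{prop:equiv}
For every $g\in G$, the function $y\mapsto d(\psi_s(gy),g\psi_s(y))$ tends to $0$ in $\nu$-measure as $s\to+\infty$.
\end{proposition}

We measure the failure of this statement by
\[
\rho(g)=\sup_{\beta>0}\ \limsup_{s\to\infty}\ \nu\{y:d(\psi_s(gy),g\psi_s(y))>\beta\}.
\]
Each element of $G$ preserves $\nu$ and is a Lipschitz map of $X$. The triangle inequality thus gives $\rho(gg')\le\rho(g)+\rho(g')$. For fixed $t$ we have $z_s(\cdot,t)\to t$ in measure, so $\rho(u_t)=0$ by~\eqref{eq:zs} and~\eqref{eq:small}.

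\subsection{The opposite horocycle.}

\begin{lemma}\label{lem:ubar}
We have $\rho(\ub_c)\to0$ as $c\to0$.
\end{lemma}

\begin{proof}
\emph{Choice of sets.} Fix $\omega\in(0,1)$, and choose $\Lambda\ge1$ with $\int(\alpha-\Lambda)^+d\nu<1/100$. Recall that $\psi_*\nu\ll\mu$. By the theorems of Lusin and Egorov, there are a good set $K$ and a compact set $E\subset Y_0\cap\psi^{-1}K$, with $\nu(Y\setminus E)<\omega/(100\Lambda)$, on which $\psi$ is continuous and $z(y,t)/t\to1$ uniformly as $t\to+\infty$. As $z$ is increasing in $t$, there is $M_0\ge1$ such that
\begin{equation}\label{eq:rough}
|z(y,t)-t|\le t/10+M_0\qquad\text{for all }y\in E,\ t\ge0.
\end{equation}
For the same reason,
\begin{equation}\label{eq:unif}
\sup\{|z(y,t)-t|:y\in E,\ 0\le t\le T\}=o(T).
\end{equation}
By the ergodic theorem, there are $E'\subset E$ with $\nu(E')>1-\omega$ and $M_1\ge1$ such that, for $y\in E'$ and $t\ge M_1$,
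\begin{equation}\label{eq:birk}
\begin{gathered}
z(y,t)\ge0.9\,t,\qquad\int_0^t(\alpha-\Lambda)^+(u_ry)\,dr\le\frac t{100},\\
|\{r\in[0,t]:u_ry\notin E\}|\le\frac t{100\Lambda}.
\end{gathered}
\end{equation}
Put $M=3M_0+3M_1$ and $\varepsilon=\varepsilon(K,M)$.

\emph{Choice of $c$.} For $y\in Y$ and $s\ge0$, set
\[
y_1=a_sy,\qquad y_2=a_s\ub_cy,\qquad Q(t)=e^{2s}q_c(e^{-2s}t)\quad(0\le t\le3e^{2s}).
\]
By~\eqref{eq:q}, we have $u_{Q(t)}y_2=p\,u_ty_1$, where $p$ is the conjugate by $a_s$ of the matrix~\eqref{eq:q} at $\theta=e^{-2s}t$. That matrix is lower triangular, so $p\to I$ as $c\to0$, uniformly in $s$ and $t$. Since $\psi$ is uniformly continuous on $E$, for every sufficiently small $|c|$ we have $0.95\le Q'\le1.05$ and
\begin{equation}\label{eq:close}
d\big(\psi(u_ty_1),\psi(u_{Q(t)}y_2)\big)<\varepsilon\quad\text{whenever }u_ty_1\in E\text{ and }u_{Q(t)}y_2\in E.
\end{equation}
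We fix such a $c$, with $|c|\le1/10$.

\emph{The matching.} Let $Y_s$ be the set of $y$ for which $y_1,y_2\in E'$. Then $\nu(Y_s)>1-2\omega$. For $y\in Y_s$, let $x=\psi(y_1)$ and $x'=\psi(y_2)$, and define
\begin{gather*}
J=\{t\in[0,3e^{2s}]:u_ty_1\in E,\ u_{Q(t)}y_2\in E\},\\
\xi(t)=z(y_1,t),\qquad\tau(\xi(t))=z(y_2,Q(t)).
\end{gather*}
The function $\xi$ is absolutely continuous and strictly increasing. For large $s$, we have $\xi(3e^{2s})>T:=2e^{2s}\ge M$. We claim that $\tau$ and $A=\xi(J)\cap[0,T]$ form a $(K,M,\varepsilon)$-matching of length $T$ between $x$ and $x'$.

Clearly $0\in A$. For $2M_1\le t\le3e^{2s}$, the bounds~\eqref{eq:birk} at $y_1$ and $y_2$ give $|[0,t]\setminus J|\le3t/(100\Lambda)$. Therefore
\[
|[0,\xi(t)]\setminus\xi(J)|=\int_{[0,t]\setminus J}\alpha(u_ry_1)\,dr\le0.03\,t+0.01\,t\le\xi(t)/10.
\]
As $\xi(2M_1)\le M$, the first condition of Definition~\ref{def:match} holds. The second follows from~\eqref{eq:close}, because
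\[
u_{\xi(t)}x=\psi(u_ty_1),\qquad u_{\tau(\xi(t))}x'=\psi(u_{Q(t)}y_2).
\]
For $t<t'$ in $J$, the cocycle identity and~\eqref{eq:rough} give $\xi(t')-\xi(t)\ge0.9(t'-t)-M_0$, and then
\[
\tau(\xi(t'))-\tau(\xi(t))\le1.2(t'-t)+M_0\le2(\xi(t')-\xi(t))+3M_0.
\]
This is the third condition, and the claim is proved.

By~\eqref{eq:unif}, we have $\tau(t)=Q(t)+o(e^{2s})$ uniformly in $t\in[0,T]$ and $y\in Y_s$. Moreover $a_{-s}x=\psi_s(y)$ and $a_{-s}x'=\psi_s(\ub_cy)$. Applying Corollary~\ref{cor:renorm} along arbitrary sequences $s_n\to\infty$ and $y_n\in Y_{s_n}$, we conclude that
\[
\sup_{y\in Y_s}d(\psi_s(\ub_cy),\ub_c\psi_s(y))\to0.
\]
Hence $\rho(\ub_c)\le2\omega$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:equiv}.}
We argue as in Mautner's lemma. Fix $r\in\R$. For $c\ne0$, choose $\theta$ with $1-c\theta=e^{-r}$. Then~\eqref{eq:q} reads
\[
u_{q_c(\theta)}\ub_cu_{-\theta}=a_r\ub_{ce^r},
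\]
so that $\rho(a_r)\le\rho(\ub_c)+\rho(\ub_{-ce^r})$. Letting $c\to0$ gives $\rho(a_r)=0$. Next, $\ub_c=a_{-r}\ub_{ce^{-2r}}a_r$, and letting $r\to\infty$ gives $\rho(\ub_c)=0$ for every $c$. The matrices $u_t$ and $\ub_c$ generate $G$, so $\rho$ vanishes identically.\qed

\section{Proof of the Main Result}\label{sec:main}

Throughout this section, $K$ is a fixed good set with $\mu(K)>0.99$, and $\varepsilon=\varepsilon(K,2)$. We use twice the following consequence of the maximal ergodic theorem. Let $\Omega$ be a set of measure at least $0.98$ for a probability preserving flow. Let $\Omega^*$ be the set of points of $\Omega$ whose orbit spends at least nine tenths of every interval $[0,t]$ in $\Omega$. Then $\Omega^*$ has measure at least $0.78$.

\subsection{Joinings close to the diagonal.}

\begin{lemma}\label{lem:isolated}
Let $\lambda$ be an ergodic $G$-invariant probability measure on $X\times X$ with first marginal $\mu$. If $\int\min\{1,d\}\,d\lambda\le\varepsilon/100$, then $\lambda$ is carried by the diagonal.
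\end{lemma}

\begin{proof}
The set $\Omega=\{(x,x'):x\in K,\ d(x,x')<\varepsilon\}$ has measure at least $0.98$. For $(x,x')\in\Omega^*$, the function $\tau(t)=t$ and the times of visit to $\Omega$ give $(K,2,\varepsilon)$-matchings of every length. Corollary~\ref{cor:renorm} with $c=0$ shows that $d(a_{-s}x,a_{-s}x')\to0$.

For each $\beta>0$, almost every point of $\{d>\beta\}$ returns to this set under $a_{-s}$ for arbitrarily large $s$. So almost every point of $\Omega^*$ lies on the diagonal. The diagonal thus has positive measure, and by ergodicity it has full measure.
\end{proof}

\subsection{Convergence of $\psi_s$.}

\begin{proof}[Proof of Theorem~\ref{thm:A}, part 1]
Convergence in measure of maps $Y\to X$ is given by the complete distance
\[
D(\varphi,\varphi')=\int\min\{1,d(\varphi(y),\varphi'(y))\}\,d\nu(y).
\]
By Lusin's theorem, the path $s\mapsto\psi_s$ is continuous for $D$. Suppose that it is not Cauchy as $s\to\infty$. By the intermediate value theorem, there are $\eta\in(0,\varepsilon/100]$ and $s_n'\ge s_n\to\infty$ with
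\[
D(\psi_{s_n},\psi_{s_n'})=\eta\qquad\text{for all }n.
\]
Let $\varphi_n=(\psi_{s_n},\psi_{s_n'})\colon Y\to X\times X$. By~\eqref{eq:marg}, the measures $(\varphi_n)_*\nu$ are tight. Along a subsequence they converge weakly to a probability measure $\lambda$, with both marginals equal to $\mu$ and with $\int\min\{1,d\}\,d\lambda=\eta$.

Let $F$ be a bounded Lipschitz function on $X\times X$. By Proposition~\ref{prop:equiv}, for every $g\in G$,
\begin{equation}\label{eq:commute}
\|F\circ\varphi_n\circ g-F\circ g\circ\varphi_n\|_{L^2(\nu)}\to0.
\end{equation}
Integrating, we see that $\lambda$ is $G$-invariant. Now apply~\eqref{eq:gap} to $F\circ\varphi_n$ and let $n\to\infty$. By~\eqref{eq:commute} and dominated convergence,
\[
\Var_\lambda(F)\le C_Y\int_G\|F\circ g-F\|_{L^2(\lambda)}^2\,dm(g).
\]
This inequality extends by density to all $F\in L^2(\lambda)$, so $\lambda$ is ergodic. Lemma~\ref{lem:isolated} then gives $\eta=0$, a contradiction.

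Hence $\psi_s$ converges in measure to a map $\zeta$. It is $G$-equivariant by Proposition~\ref{prop:equiv}, and $\zeta_*\nu=\mu$ by~\eqref{eq:marg}.
\end{proof}

\subsection{Triviality of the time-change.}

\begin{proof}[Proof of Theorem~\ref{thm:A}, part 2]
Let $\Omega$ be the set of $y\in a_{-s}Y_0$, on whose orbit $\zeta$ is equivariant, such that
\[
\zeta(y)\in K,\qquad d(\zeta(y),\psi_s(y))<\varepsilon,\qquad z_s(y,t)\le2t+2\ \text{ for all }t\ge0.
\]
The function $\sup_{t\ge0}(z(\cdot,t)-2t)$ is finite almost everywhere, so the measure of the set where the last condition holds tends to $1$ as $s\to\infty$. We can therefore fix $s$ so that $\nu(\Omega)\ge0.98$.

Let $y\in\Omega^*$. By~\eqref{eq:zs}, the function $\tau=z_s(y,\cdot)$ and the times of visit to $\Omega$ give $(K,2,\varepsilon)$-matchings of every length between $\zeta(y)$ and $\psi_s(y)$. Fix lifts of these two points at distance less than $\varepsilon$. The Basic Lemma provides a matrix $h$, independent of the length, with $\|h-I\|\le1/100$ and such that
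\[
\|u_{\tau(t)}hu_{-t}-I\|\le1/100
\]
on a set of times $t\ge0$ of lower density at least $0.8$.

The lower right entry of~\eqref{eq:entries} forces $h_{21}=0$. The upper right entry then gives $|\tau(t)h_{22}-th_{11}|\le1/50$ at these times. Since $\tau(t)/t\to1$, we have $h_{11}=h_{22}$. Consequently
\begin{equation}\label{eq:bounded}
|z_s(y,t)-t|\le1\quad\text{on a set of }t\ge0\text{ of lower density at least }0.8.
\end{equation}

To deduce that the cocycle is a coboundary, we use a variant of the criterion of Moore and Schmidt~\cite{MS}. For $y\in a_{-s}Y_0$, let $\sigma_0(y)\in[-\infty,\infty]$ be the infimum of the real numbers $r$ for which the set $\{t\ge0:z_s(y,t)-t>r\}$ has upper density at most $1/2$. The function $\sigma_0$ is measurable. Upper density is invariant under translations, so the cocycle identity gives
\[
\sigma_0(y)=z_s(y,t)-t+\sigma_0(u_ty)\qquad\text{for all }t\in\R.
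\]
By~\eqref{eq:bounded}, $\sigma_0$ is finite on $\Omega^*$. By ergodicity it is finite almost everywhere. The function $\sigma(y)=e^{2s}\sigma_0(a_{-s}y)$ then satisfies $z(y,t)=t+\sigma(y)-\sigma(u_ty)$, as required.

It follows that $\Psi(y)=u_{\sigma(y)}\psi(y)$ satisfies $\Psi(u_ty)=u_t\Psi(y)$. The set of $\mu$-generic points for $(u_t)$ is invariant and has full measure for $\psi_*\nu$. It thus has full measure for the invariant measure $\Psi_*\nu$, which must then equal $\mu$.

Finally, suppose that $\psi$ is an isomorphism. On an invariant conull set, $\Psi(y)=\Psi(y')$ implies $y'=u_ty$ for some $t$, and so $u_t\Psi(y)=\Psi(y)$. As $\mu$-a.e.\ horocycle is non-periodic, $t=0$. Hence $\Psi$ is an isomorphism.
\end{proof}

\section{Proof of Theorems~\ref{thm:B} and~\ref{thm:C}}\label{sec:BC}

\subsection{The classification.}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
An affine measure of dimension $2$ is the Haar measure on a quotient of $G$ by a lattice, so its horocycle flow is loosely Kronecker~\cite{Ra78}, \cite[Corollary~1.2]{KVW}. This proves that each of the two stated conditions is sufficient.

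Conversely, let $\psi\colon X_1\to X_2$ be a Kakutani equivalence, with generator $\alpha$ normalised to have mean one. By symmetry, we may assume that $\dim\mu_2\ge3$. Theorem~\ref{thm:A} gives an equivariant map $\zeta=\lim\psi_s$ with $\zeta_*\mu_1=\mu_2$. As $\mu_2$ is not carried by one orbit, neither is $\mu_1$. Hence $\dim\mu_1\ge3$.

The map $\psi^{-1}$ is a Kakutani equivalence with generator $1/(\alpha\circ\psi^{-1})$, which has mean one for $\mu_2$. By Theorem~\ref{thm:A} again, the maps $(\psi^{-1})_s=\psi_s^{-1}$ converge in $\mu_2$-measure to a map $\zeta'$. By~\eqref{eq:marg}, the densities of the measures $(\psi_s)_*\mu_1$ are uniformly integrable. This has two consequences. First,
\[
D(\mathrm{id},\zeta'\circ\psi_s)=D(\psi_s^{-1}\circ\psi_s,\zeta'\circ\psi_s)\to0.
\]
Second, applying Lusin's theorem to $\zeta'$, we have $D(\zeta'\circ\psi_s,\zeta'\circ\zeta)\to0$. Thus $\zeta'\circ\zeta=\mathrm{id}$, and $\zeta$ is an isomorphism of $G$-spaces.

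The last assertion of the theorem follows by comparing with the stratum of tori, which has dimension $2$.
\end{proof}

We also obtain the analogue of Ratner's theorem~\cite{Ra86} for two time-changed flows, with no regularity assumption.

\begin{corollary}
Let $\mu_1,\mu_2$ be affine measures of dimension at least $3$, and let $\alpha_i>0$ have mean one for $\mu_i$. If the time-changes generated by $\alpha_1$ and $\alpha_2$ are isomorphic, then there is an isomorphism $\Psi$ of the unperturbed horocycle flows such that $\alpha_1$ is cohomologous to $\alpha_2\circ\Psi$.
\end{corollary}

\begin{proof}
An isomorphism $\psi$ of the time-changes is a Kakutani equivalence of the horocycle flows. Its generator $\alpha_1/(\alpha_2\circ\psi)$ has mean one. With $\sigma$ and $\Psi$ as in Theorem~\ref{thm:A},
\[
\int_0^t\alpha_1(u_ry)\,dr=\int_{-\sigma(y)}^{t-\sigma(u_ty)}\alpha_2(u_r\Psi(y))\,dr .
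\]
So $y\mapsto\int_0^{-\sigma(y)}\alpha_2(u_r\Psi(y))\,dr$ is a transfer function.
\end{proof}

\subsection{The earthquake flow.}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By~\cite[Theorem~1.1]{Mi}, the earthquake flow in genus $\mathsf g\ge2$, with its natural invariant measure, is isomorphic to the horocycle flow of the Masur--Veech measure on unit area quadratic differentials with simple zeros.

Sending such a differential to its orientation double cover defines a $G$-equivariant map into a stratum of translation surfaces. This map is injective. Indeed, the stabiliser of a zero in the automorphism group of the covering Riemann surface is cyclic, and the deck transformation is its only involution. We may therefore regard the Masur--Veech measure as an affine measure, of dimension $6\mathsf g-6\ge3$. Masur--Veech measures on strata of translation surfaces of genus at least two also have dimension at least $3$.

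In both cases, Veech proved that the entropy of $(a_s)$ equals the complex dimension of the stratum~\cite{Ve}. Hence isomorphic $G$-spaces of this kind have the same dimension. The assertions on Kakutani equivalence now follow from Theorem~\ref{thm:B}, and those on time-changes from Theorem~\ref{thm:A}.
\end{proof}

\appendix
\section{The Diophantine Condition}

In this appendix we prove Proposition~\ref{prop:DC}. We use the Remez-type inequality of Brudnyi and Ganzburg~\cite{BG} in the following form. If $F\ne0$ is a real polynomial of degree at most $3$ on the unit ball of a Euclidean space, then the set where $|F|\le\delta\sup|F|$ has measure $O(\delta^{1/3})$, with a constant depending only on the dimension.

Let $n=\dim H$ and $N_0=3n^2+3$, so that $N=N_0+1$. We fix an integral basis of $H$ and the associated Euclidean norms. Let $W\subset H$ be a subspace of dimension at least $3$, and let $\iota\colon W\to H$ be the inclusion. For an $n\times n$ matrix $B$ and $Z=(Z_1,Z_2)\in W\times W$, define
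\[
\Delta(B)=\min_{c\in\R}\|B|_W-c\,\iota\|,\qquad F_B(Z)=BZ_1\wedge Z_1\wedge Z_2 .
\]

\begin{lemma}\label{lem:app}
For Lebesgue a.e.\ $Z\in W\times W$ there is $C$ such that every non-zero integer matrix $B$ satisfies
\[
\Delta(B)\le C\|B\|^{N_0}|F_B(Z)|.
\]
\end{lemma}

\begin{proof}
Suppose that $F_B$ vanishes identically, and let $Z_1\ne0$. Then $BZ_1$ lies in every plane of $W$ containing $Z_1$. Since $\dim W\ge3$, it is a multiple of $Z_1$. So $B|_W$ is scalar.

The linear map $B|_W\mapsto F_B$ is thus injective on $\operatorname{Hom}(W,H)/\R\iota$. Hence some coordinate of $F_B$ has supremum at least $c_W\Delta(B)$ on the unit ball, where $c_W>0$ depends only on $W$. The set of $Z$ in this ball with $|F_B(Z)|<\|B\|^{-N_0}\Delta(B)$ therefore has measure $O(\|B\|^{-n^2-1})$.

These measures are summable over the non-zero integer matrices. By the Borel--Cantelli lemma, almost every $Z$ belongs to finitely many of these sets. Moreover, for almost every $Z$ we have $F_B(Z)\ne0$ for all integer matrices with $\Delta(B)>0$. This proves the lemma in the unit ball, and the general case follows by homogeneity.
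\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:DC}]
The first part of Definition~\ref{def:DC} holds at every point, for some $C$. Indeed, suppose that $d(\gamma_j\xb,c_j\xb)\to0$. Then $c_j^{-1}\gamma_j\xb\to\xb$, and comparing areas gives $c_j\to1$. By proper discontinuity, $\gamma_j\xb=\xb$ for large $j$.

We turn to the second part. The conclusion of Lemma~\ref{lem:app} is invariant under scaling. So $\mu$-a.e.\ $x$ has a lift $\xb$ whose periods $Z$ lie in $W\times W$, for some $W$ of dimension $\dim\mu\ge3$, and satisfy this conclusion. In what follows, $C$ denotes constants depending only on $\xb$.

Let $\gamma,g,P,\delta$ be as in Definition~\ref{def:DC}, and put $B=B_\gamma$. For $w\in H$, the estimates~\eqref{eq:AG} and~\eqref{eq:lip} give
\[
\|Bw\|_\xb\le2\|Bw\|_{\gamma g^{-1}\xb}=2\|w\|_{g^{-1}\xb}\le2P\|w\|_\xb .
\]
Hence $\|B\|\le CP$. The periods of $\gamma g^{-1}\xb$ are $g^{-1}BZ$, so~\eqref{eq:small} yields
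\[
|BZ-gZ|\le CP\delta .
\]
The first component of $gZ$ is a linear combination of $Z_1$ and $Z_2$. It follows that $|F_B(Z)|\le CP\delta$, and Lemma~\ref{lem:app} gives $\Delta(B)\le CP^N\delta$.

For the number $c$ which realises $\Delta(B)$, we obtain $|gZ-cZ|\le CP^N\delta$. Since $Z_1$ and $Z_2$ are linearly independent, we conclude that $\|g-cI\|\le CP^N\delta$.
\end{proof}

\end{document}
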